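\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{fact*}{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Linear statistics of critical $\beta$-ensembles]{Linear statistics of critical $\beta$-ensembles, Stein identities, and particle insertion}
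\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the asymptotic law of the linear statistics of a $\beta$-ensemble on the real line, for every $\beta>0$ and every confining real analytic potential. No non-criticality is assumed: the equilibrium density may vanish inside its support or to high order at an edge, and the effective potential may vanish outside the support. The argument also applies to $C^{2,\alpha}$ potentials with finitely many singular points of finite order in the support. It combines the Stein identity given by Dyson Brownian motion with a second identity, obtained by inserting one particle.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about linear statistics of $\beta$-ensembles whose equilibrium measure is allowed to be critical. We take $(x_1,\dots,x_n)\in\R^n$ with density proportional to
\begin{equation}\label{eq:ens}
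\prod_{j<k}|x_j-x_k|^\beta\prod_{j=1}^n e^{-\beta nV(x_j)},
\end{equation}
let $\mu$ be the limit of the empirical measure, and ask for the asymptotic law of
\begin{equation}
\nu_n(f)=\sum_{j=1}^nf(x_j)-n\int f\,d\mu .
\end{equation}
We do not assume that the density of $\mu$ is positive inside its support, or that it behaves like a square root at the edges.

The main result is an asymptotic formula for the Laplace transform of $\nu_n(f)$, valid for all $\beta>0$ and all $f$ of class $C^{1,\alpha}$. When the support is an interval, it says that $\nu_n(f)$ is asymptotically Gaussian. The variance is the same as in the non-critical case, while the zeros of the density contribute to the mean. For several intervals a discrete Gaussian variable is added. Together with a complement on singular points outside the support, this covers every confining real analytic potential.

Our starting point is the work of Webb \cite{webb}, who used Dyson Brownian motion to run Stein's method for the circular $\beta$-ensemble and suggested that other $\beta$-ensembles could be treated in the same way. Lambert, Ledoux and Webb \cite{llw} did this for non-critical potentials with one cut. Like Johansson's loop equation method \cite{joh}, the approach requires a vector field which is a flux divided by the density of $\mu$. Where the density vanishes the flux has to vanish too, and this imposes linear conditions on $f$. Bekerman, Lebl\'e and Serfaty \cite{bls} proved a central limit theorem for the test functions satisfying these conditions. To reach all test functions one has to understand how particles pass from one side of a zero to the other. We obtain this information by inserting a particle on either side and showing that the cost of doing so is universal.

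For non-critical analytic potentials the limit law is known, by \cite{joh} for one cut and by Shcherbina \cite{shch} and Borot and Guionnet \cite{bg} for several. For $\beta=2$ critical potentials are accessible through orthogonal polynomials \cite{dkmvz,bd}. For general $\beta$ the critical case has remained open, as has the question of how much smoothness $V$ needs; both problems are pointed out in the recent work \cite{bgg}. We settle the first for analytic potentials. As for the second, we need only $V\in C^{2,\alpha}$, several derivatives fewer than \cite{bls,llw}, but we do not claim that this is optimal.

Several ingredients have precedents. The partition functions below are of the kind used in \cite{bls}. Computing a chemical potential by inserting a particle is an idea of Widom \cite{widom}. Our rigidity bound combines conditioning on all particles but one, as in Ameur \cite{ameur}, with a discrepancy argument in the style of Erd\H{o}s--Tur\'an and Blatt \cite{blatt}. Conditioning on the outside of a block and then using convexity in the gaps goes back to Bourgade, Erd\H{o}s and Yau \cite{bey}; see also \cite{ehl}.

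Section \ref{sec:main} contains the definitions and the main result. Section \ref{sec:ident} derives the two identities, and Section \ref{sec:est} proves the estimates needed to use them. These are put together in Section \ref{sec:proof}. In Section \ref{sec:out} we apply the result to singular points outside the support.

\section{The $\beta$-ensemble, its equilibrium measure, and the main result}\label{sec:main}

We first fix the model and the quantities that enter the limit law. Densities are identified with measures, and for signed measures we write $\sigma(f)=\int f\,d\sigma$ and
\[
U^\sigma(z)=\int\log|z-y|\,\sigma(dy),\qquad I(\sigma,\tau)=-\tau(U^\sigma),\qquad I(\sigma)=I(\sigma,\sigma).
\]
A measure of total mass zero is called \emph{neutral}. The form $I$ is positive definite on compactly supported neutral measures of finite energy.

\begin{definition}
Let $\beta>0$, and let $V:\R\to\R$ be continuous with $\liminf_{|x|\to\infty}V(x)/\log|x|>1$. The \emph{$\beta$-ensemble} is the probability measure with density proportional to \eqref{eq:ens}. The \emph{equilibrium measure} $\mu$ is the probability measure minimizing $\frac12I(\mu)+\mu(V)$, and $S$ is its support. The \emph{effective potential} is $\zeta=V-U^\mu-c_V$, where the constant is such that $\zeta=0$ on $S$ and $\zeta\ge0$ on $\R$.
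\end{definition}

\begin{assumption}\label{ass}
There are a finite set $\Sigma\subset S$ and constants $C,p>0$, $\alpha\in(0,1)$ such that, with $d(x)=\min(1,\dist(x,\Sigma))$:
\begin{itemize}
\item[(A1)] $S$ is a union of disjoint compact intervals $S_1,\dots,S_q$ of positive length with endpoints in $\Sigma$, and $\mu$ has a bounded density $\rho$;
\item[(A2)] $\rho\ge d^p/C$ on $S$, and $\zeta\ge d^p/C$ outside $S$;
\item[(A3)] for $0<\delta<1$, the $C^{1,\alpha}$ norm of $\rho$ on $S\cap\{d\ge\delta\}$ is at most $C\delta^{-p}$.
\end{itemize}
The set $B=S\setminus\Sigma$ is called the \emph{bulk}.
\end{assumption}

\begin{remark}\label{rem:analytic}
For $V\in C^2$ one has $\pi^2\rho^2=\max(-P,0)$, and $\zeta'^2=P$ outside $S$, where
\[
P(x)=V'(x)^2-2\int\frac{V'(x)-V'(y)}{x-y}\,\mu(dy);
\]
see \cite{dkm}. If $V$ is real analytic, so is $P$, and Assumption \ref{ass} holds as soon as $\zeta>0$ outside $S$. This last condition is removed in Section \ref{sec:out}. If $V\in C^{2,\alpha}$, then $\rho$ is bounded, and (A3) follows from the boundary Schauder estimate for the harmonic function $U^\mu$ in the upper half plane, which equals $V-c_V$ on $S$. The assumption then asks only that there be finitely many singular points, each of finite order and none outside $S$.
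\end{remark}

Let $\Pi$ be the monic polynomial whose roots are the endpoints of the $S_i$. Let $\cA\subset L^{3/2}(S)$ be the space of densities $u/\sqrt{|\Pi|}$ on $S$ with $u$ H\"older continuous. We write $\vec\sigma=(\sigma(S_1),\dots,\sigma(S_q))$.

\begin{fact*}[{\cite[Chapter 11]{musk}}]
If $f$ is $C^{1,\alpha}$ near $S$, then the $\sigma\in\cA$ with $(U^\sigma)'=f'$ in the interior of $S$ form an affine space of dimension $q$.
\end{fact*}

Positivity of $I$ and linear algebra give two consequences. There is a unique $\sigma\in\cA$ of prescribed total mass such that $U^\sigma-f$ is constant on $S$; we denote the neutral one by $\sigma_f$. Also, for $m\in\R^q$ there is a unique $e_m\in\cA$ with $\vec e_m=m$ whose potential is constant on each $S_i$.

\begin{definition}
Put $\gamma=\frac1\beta-\frac12$. For $m,\theta\in\R^q$ with $\sum\theta_i\in\Z$, let
\[
G(m)=\exp\Big(-\frac\beta2I(e_m)-\beta\gamma\,e_m(\log\rho)\Big),\qquad \Theta(\theta)=\sum_{m\in\Z^q-\theta,\ \sum m_i=0}G(m).
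\]
The function $\Theta$ is positive, continuous and $\Z^q$-periodic. It equals $1$ if $q=1$.
\end{definition}

\begin{theorem}\label{th:main}
Let $\beta>0$, let Assumption \ref{ass} hold, and let $f$ be a bounded real Borel function which is $C^{1,\alpha}$ near $S$. Put
\[
\mathsf m(f)=\Big(\frac1\beta-\frac12\Big)\int\log\rho\,d\sigma_f,\qquad \mathsf v(f)=\frac1\beta I(\sigma_f).
\]
Then, as $n\to\infty$,
\begin{equation}\label{eq:main}
\E\,e^{\nu_n(f)}=(1+o(1))\,e^{\mathsf m(f)+\mathsf v(f)/2}\,\frac{\Theta(n\vec\mu-\vec\sigma_f/\beta)}{\Theta(n\vec\mu)}.
\end{equation}
In particular, if $S$ is an interval, $\nu_n(f)$ converges in law, and with all moments, to a Gaussian variable of mean $\mathsf m(f)$ and variance $\mathsf v(f)$.
\end{theorem}

\begin{remark}
Write $\sigma_f=\sigma^0+e_t$ with $t=\vec\sigma_f$. Completing the square shows that the main term in \eqref{eq:main} is the Laplace transform of a sum of two independent variables. One is Gaussian with mean $\gamma\sigma^0(\log\rho)$ and variance $I(\sigma^0)/\beta$. The other is $e_\xi(f)$, where $\xi\in\Z^q-n\vec\mu$ has sum zero and law proportional to $G$. So true gaps in the support produce a discrete variable, and zeros of $\rho$ do not.
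\end{remark}

\begin{remark}
The basic critical example is $V=x^4/8-x^2/2$, with $\rho=\frac{x^2}{2\pi}\sqrt{4-x^2}$. If $f(2\cos\theta)=\sum_{k\geq0}a_k\cos k\theta$, then
\[
\mathsf m(f)=\gamma\Big(2f(0)+\frac{f(2)+f(-2)}2-3a_0\Big),\qquad \mathsf v(f)=\frac1{2\beta}\sum_{k\ge1}ka_k^2 .
\]
\end{remark}

\section{Stein identities and particle insertion}\label{sec:ident}

In this section we restate the theorem in terms of partition functions, sketch the argument, and derive the two identities on which it rests. Throughout,
\[
\Lambda=\log^3n,\qquad R=\Lambda^3,\qquad L=\lfloor n^{1/4}\rfloor,
\]
and $n$ is large. A configuration is identified with the measure $X=\sum_j\delta_{x_j}$. For neutral $\nu$ we write $\|\nu\|_*=\sup_x|\nu((-\infty,x])|$.

\subsection{Partition functions}
Let $\tau\in L^{3/2}(S)$ have integer mass $k$. We put $N=n+k$ particles in the \emph{background} $b=n\rho+\tau$. With $\cE(\nu)=-\iint_{x\ne y}\log|x-y|\,\nu(dx)\nu(dy)$, define
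\[
H_\tau(X)=\frac12\cE(X-b)+n\sum_j\zeta(x_j),\qquad \cZ(\tau)=\frac1{N!}\int_{\R^N}e^{-\beta H_\tau}.
\]
The corresponding probability measure $\PP_\tau$ is \eqref{eq:ens} with $N$ particles and with $nV+U^\tau$ in place of $nV$. In particular $\PP_0$ is the $\beta$-ensemble. Expanding $\cE$ gives, for neutral $\sigma$,
\begin{equation}\label{eq:shift}
\frac{\cZ(\tau+\sigma)}{\cZ(\tau)}=e^{-\frac\beta2I(\sigma)}\,\E_\tau\, e^{-\beta(X-b)(U^\sigma)} .
\end{equation}
We normalize by setting $\lambda_\beta=(\pi\beta)^{\beta/2}/\Gamma(1+\beta/2)$ and
\begin{equation}
\Phi_n(\tau)=\log\frac{\cZ(\tau)}{\cZ(0)}-k\log\big(\lambda_\beta n^{\beta/2-1}\big)+\beta\gamma\,\tau(\log\rho).
\end{equation}
Theorem \ref{th:main} will follow from the case $k=0$ of the next statement.

\begin{proposition}\label{pr:main}
Under Assumption \ref{ass}, for every $\tau\in\cA$ of integer mass,
\[
\Phi_n(\tau)=\log\Theta(n\vec\mu+\vec\tau)-\log\Theta(n\vec\mu)+o(1).
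\]
\end{proposition}

The plan is as follows. The Stein identity shows that $\Phi_n$ is asymptotically unchanged when mass is moved within a component of $B$. The insertion identity shows the same when a unit mass is added to a component. So $\Phi_n$ is asymptotically a periodic function of the masses of the components. By \eqref{eq:shift} it is also convex up to an error given by the energy, and mass can be moved across a single point with arbitrarily small energy. A periodic convex function is constant, so only the masses of the intervals $S_i$ matter.

\subsection{Dyson Brownian motion and the Stein identity}
Dyson Brownian motion with stationary law $\PP_\tau$ has generator $\sum_j(\partial_j^2-\beta\,\partial_jH_\tau\,\partial_j)$. As in \cite{webb,llw}, we use that the generator applied to a linear statistic has mean zero. The resulting identity is also the first loop equation of \cite{joh}. Let $Q_\psi(x,y)=(\psi(x)-\psi(y))/(x-y)$, with $Q_\psi(x,x)=\psi'(x)$.

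\begin{lemma}\label{le:stein}
Let $J\in C_c^\infty(B)$, and suppose that $b$ is positive and $C^{1}$ near the support of $J$. With $\psi=J/b$ and $\nu=X-b$,
\begin{equation}\label{eq:stein}
\E_\tau\,\nu(U^{J'})=\gamma\int J'\log b+\E_\tau\Big[\gamma\,\nu(\psi')+\frac12\iint Q_\psi\,d\nu\,d\nu\Big].
\end{equation}
\end{lemma}

\begin{proof}
Integrate $\sum_j\partial_j(\psi(x_j)e^{-\beta H_\tau})$ over $\R^N$. Since $\zeta=0$ on $B$, we get
\[
\E_\tau\Big[\gamma X(\psi')+\frac12\iint Q_\psi\,dX\,dX-X\big(\psi\,(U^b)'\big)\Big]=0 .
\]
Substitute $X=b+\nu$ and use the identities
\[
\frac12\iint Q_\psi\,db\,db=b\big(\psi(U^b)'\big),\qquad \int Q_\psi(\cdot,y)b(y)\,dy=\psi\,(U^b)'-U^{J'},
\]
together with $b(\psi')=-\int Jb'/b=\int J'\log b$.
\end{proof}

\subsection{Inserting a particle}\label{sec:ins}
Fix a smooth probability density $\varphi$ supported in $[2,3]$. Given $x_0$, write $\varphi_\ell(x)=\ell^{-1}\varphi((x-x_0)/\ell)$. Suppose that $b$ is constant, equal to $1/\eps$, on a window $[x_0-L\eps,x_0+4L\eps]\subset B$. We use the \emph{microscopic coordinate} $(x-x_0)/\eps$. In it, $b$ is Lebesgue measure on $[-L,4L]$, and $b^-=b-\varphi_{L\eps}$ has density $1-L^{-1}\varphi(\cdot/L)$ there.

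For a configuration $Y$ of $N-1$ points and $s\in[0,L]\setminus Y$, put
\[
T(y)=y+\mathbf 1_{y>s}-F(y/L),\qquad X=T_*Y+\delta_{s+1/2},
\]
where $F$ is the distribution function of $\varphi$. Thus we open a unit cell at $s$, put a particle at its centre, and absorb the displacement smoothly on $[2L,3L]$. The map $(Y,s)\mapsto(X,s+\frac12)$ is a bijection onto the pairs $(X,x)$ such that $x\in X\cap[\frac12,L+\frac12]$ and no other point of $X$ is within distance $\frac12$ of $x$.

The cost of this operation is local. For $t>0$ let
\begin{gather*}
D^+(t)=Y((s,s+t])-t,\qquad D^-(t)=Y([s-t,s))-t,\\
v(t)=\log(1+1/t),\qquad u(t)=\log(t+\tfrac12)-\int_0^1\log(t+r)\,dr,
\end{gather*}
and define
\begin{multline}\label{eq:W}
W(Y,s)=\beta\int_0^R\!\!\int_0^Rv''(t+t')D^-(t)D^+(t')\,dt\,dt'\\
-\beta\int_0^Ru'(t)\big(D^-(t)+D^+(t)\big)dt .
\end{multline}
Note that $|v''(t)|\le\min(t^{-2},2t^{-3})$, and that $u'$ is integrable at $0$ and $O(t^{-3})$ at infinity.

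\begin{lemma}\label{le:ins}
The quantities $\|X-b\|_*$ and $\|Y-b^-\|_*$ differ by at most $1$. There is a constant $c_\beta>0$ such that, uniformly over $\|Y-b^-\|_*\le\Lambda$ and $\dist(s,Y)\ge\frac18$,
\begin{equation}\label{eq:ins}
e^{-\beta H_\tau(X)}\,dX=c_\beta\,\eps^{1-\beta/2}\,e^{W(Y,s)+o(1)}\,e^{-\beta H_{\tau-\varphi_{L\eps}}(Y)}\,dY\,ds .
\end{equation}
Here $dX$ and $dY$ are Lebesgue measures in the original coordinate.
\end{lemma}

\begin{proof}
Passing to the microscopic coordinate changes $\cE$ of a neutral system of $N$ particles by $-N\log\eps$, and each $dx_j$ by a factor $\eps$. This accounts for $\eps^{1-\beta/2}$. The terms with $\zeta$ do not change, since $T$ moves only points of the window.

Let $\nu=Y-b^-$ and $\kappa=\delta_{s+1/2}-\mathbf 1_{[s,s+1]}$. The map $T$ sends $b^-$ to $b-\mathbf 1_{[s,s+1]}$, so $X-b=T_*\nu+\kappa$. This gives the first claim. Write $T=T_2\circ T_1$ with $T_1(y)=y+\mathbf 1_{y>s}$ and $T_2(x)=x-F((x-1)/L)$. Then $X-b=(T_2)_*\nu_1$, where $\nu_1=(T_1)_*\nu+\kappa$.

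The map $T_1$ changes only distances across $s$, and $U^\kappa=u(t)$ at distance $t$ from the cell. Hence
\[
\frac12\big(\cE(\nu)-\cE(\nu_1)\big)=\iint_{y<s<y'}v(y'-y)\,d\nu\,d\nu+\int u(|y-s|)\,d\nu-\frac12\cE(\kappa).
\]
Integrate by parts in the masses $\nu((s,s+t])$ and $\nu([s-t,s))$. These are bounded by $2\Lambda$, equal $D^\pm(t)$ for $t\le R$, and equal $-t$ for $t<\frac18$, so there are no boundary terms. The first two terms therefore equal $W/\beta+O(\Lambda^2/R)$. The third is an absolute constant.

Since $\cE$ omits the diagonal,
\[
\cE(\nu_1)-\cE(X-b)=\iint\log Q_{T_2}\,d\nu_1\,d\nu_1-\sum_{y\in Y}\log T'(y).
\]
After rescaling by $L$, the kernel $\log Q_{T_2}$ becomes $\log(1-Q_F/L)$. The functions $\partial_x\partial_yQ_F$ and $\partial_xQ_F\,\partial_yQ_F$ are integrable on $\R^2$. Indeed, they vanish when $x,y$ lie on the same side of $[2,3]$, are $O(|x-y|^{-3})$ when $x,y$ lie on opposite sides, and are $O((1+|x-y|)^{-2})$ everywhere. So $\partial_x\partial_y\log Q_{T_2}$ has $L^1$ norm $O(1/L)$, and the double integral is $O(\Lambda^2/L)$.

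Finally, the Jacobian of the change of variables is $\prod_{y\in Y}T'(y)$, and
\[
\sum_{y\in Y}\log T'(y)=(b^-+\nu)\big(\log(1-L^{-1}\varphi(\cdot/L))\big)=-1+O(\Lambda/L).
\]
This proves \eqref{eq:ins} with $\log c_\beta=\frac\beta2-1-\frac\beta2\cE(\kappa)$.
\end{proof}

\section{Rigidity and local estimates}\label{sec:est}

To use the two identities we need a bound on $\|X-b\|_*$, a bound on the quadratic term in \eqref{eq:stein}, and a law of large numbers for local functions such as $W$.

We call an ensemble \emph{admissible} if it has the form \eqref{eq:ens} with $N$ particles and with $nV+g$ in place of $nV$, where $|N-n|\le A$ and $|g(x)|\le A\log(n+|x|)$ for a constant $A$. All estimates are uniform for fixed $A$. We call $\tau$ admissible if it has integer mass, $\|\tau\|_1=O(1)$ and $\|\tau\|_{3/2}=n^{O(1)}$. In that case $\PP_\tau$ is admissible.

\subsection{Rigidity}

\begin{proposition}\label{pr:rig}
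Assume only \textup{(A1)}, and let $h=U^{X-N\mu}$. In an admissible ensemble the following hold with probability at least $1-n^{-10}$:
\begin{itemize}
\item[(a)] $h\le C\log n$ on $\C$, and $h(z)\ge-C\log n$ for $\operatorname{Im}z\ge1/n$;
\item[(b)] $n\zeta(x_j)\le C\log n$ and $|x_j-x_k|\ge n^{-C}$ for all $j\ne k$;
\item[(c)] $\|X-N\mu\|_*\le C\log^2n$.
\end{itemize}
\end{proposition}

\begin{proof}
The function $h_j=h-\log|\cdot-x_j|$ does not depend on $x_j$. It is subharmonic outside $S$ and tends to $-\infty$ at infinity, so $M_j=\sup_\C h_j$ is attained at some $x^*\in S$. Since $\rho$ is bounded, $NU^\mu$ varies by $o(1)$ on the disc $|z-x^*|\le n^{-2}$. On this disc the modulus of $\prod_{k\ne j}(z-x_k)$ is therefore at most twice its value at $x^*$. By Schwarz's lemma it is at least half that value for $|z-x^*|\le n^{-2}/6$. Hence $\int_Se^{\beta h_j}\ge cn^{-2}e^{\beta M_j}$.

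It follows that the density of $x_j$ given the other particles is at most
\[
(n+|x|)^Ce^{-\beta\Delta_j(x)},\qquad \Delta_j(x)=M_j-h_j(x)+n\zeta(x)\ge n\zeta(x).
\]
As $\zeta\ge c\log|x|$ for large $|x|$, we get $\E e^{\beta\Delta_j(x_j)/2}\le n^C$. By Markov's inequality, with the required probability, $\Delta_j(x_j)\le C\log n$ for all $j$. The rest of the proof is deterministic. We already have the first bound in (b), and in particular all particles lie in a fixed compact set.

The function $h$ is subharmonic on the complement of $S$ in the Riemann sphere and vanishes at infinity. So $M=\sup_\C h$ satisfies $0\le M=\max_Sh\le M_j+C$, and
\begin{equation}\label{eq:hj}
h_j(x_j)\ge M-C\log n\qquad\text{for all }j.
\end{equation}
Let $\tilde h(z)=\frac n2\int_{-1/n}^{1/n}h(z+it)\,dt$. This function is continuous, vanishes at infinity, and is superharmonic off the segments $[x_j-i/n,x_j+i/n]$. For real $y$ we have $|x_j+iy-x_k|\ge|x_j-x_k|$ and $|U^\mu(x_j+iy)-U^\mu(x_j)|\le\pi\|\rho\|_\infty|y|$. Thus $\tilde h\ge h_j(x_j)-C\log n$ on the $j$th segment. By \eqref{eq:hj} and the minimum principle, $\tilde h\ge M-C\log n$ everywhere. Evaluating at infinity gives $M\le C\log n$.

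For real $x$, the modulus $|x+it-x_k|$ increases with $|t|$, so $h(x+i/n)\ge\tilde h(x)-C$. The minimum principle in the half plane completes the proof of (a). The same monotonicity gives, for $k\ne j$,
\[
M\ge h(x_j+i/n)\ge h_j(x_j)-2\log n-\log|x_j-x_k|-C,
\]
which with \eqref{eq:hj} completes the proof of (b).

For (c), let $D$ be the distribution function of $X-N\mu$, and let $\Psi(z)=\int D(t)(z-t)^{-1}dt$. Then $\operatorname{Re}\Psi=h$, and $-\operatorname{Im}\Psi/\pi$ is the Poisson integral of $D$. By (a), $|\Psi'(z)|\le C\log n/\operatorname{Im}z$ for $\operatorname{Im}z\ge2/n$. By the Borel--Carath\'eodory inequality at infinity, $|\Psi|\le C\log n$ outside a fixed disc. Integrating vertically, we find $|\Psi(x+2i/n)|\le C\log^2n$ for all real $x$.

Let $D^*=\sup|D|$, and suppose that $D(x)\ge0.9D^*$. Since $D$ decreases at rate at most $Cn$, we have $D\ge0.9D^*-C$ on $[x,x+40/n]$. This interval has harmonic measure more than $0.9$ seen from $x+(20+2i)/n$. The Poisson integral of $D$ at that point is therefore at least $D^*/2-C$, and $D^*\le C\log^2n$. If instead $D(x)\le-0.9D^*$, use the interval to the left of $x$.
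\end{proof}

From now on Assumption \ref{ass} is in force. We call a configuration \emph{rigid} if
\[
\|X-N\mu\|_*\le\Lambda/2,\qquad n\zeta(x_j)\le\Lambda,\qquad |x_j-x_k|\ge e^{-\Lambda/2}\quad(j\ne k).
\]
For rigid $X$ and admissible $\tau$ of mass $N-n$ we have $\|X-b\|_*\le\Lambda-1$. Moreover, at most $C\Lambda$ particles lie outside $S$, and by (A2) they are within distance $n^{-c}$ of it.

\begin{corollary}\label{co:comp}
Let $\tau$ be admissible.
\begin{itemize}
\item[(a)] If $r$ is neutral, supported in $S$, and $\|r\|_{3/2}=o(1/\Lambda)$, then $\Phi_n(\tau+r)-\Phi_n(\tau)\to0$, and the total variation distance between $\PP_{\tau+r}$ and $\PP_\tau$ tends to zero.
\item[(b)] Let $w$ be constant on $S$ and H\"older continuous near $S$, with $w(x)=O(\log(2+|x|))$. Multiplying the unnormalized density of an admissible ensemble of $N=n+\tau(\R)$ particles by $e^{(X-b)(w)}$ changes its integral by a factor $1+o(1)$.
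\end{itemize}
\end{corollary}

\begin{proof}
In each case we compare two admissible ensembles, and both give probability $1-o(1)$ to the rigid configurations. So it suffices that the ratio of the unnormalized densities tends to $1$ uniformly on these. In (a), $(U^r)'$ is a multiple of the Hilbert transform of $r$, so $|(X-b)(U^r)|\le C\Lambda\|r\|_{3/2}$. Also $I(r)\to0$, and $r(\log\rho)\to0$ because $\log\rho\in L^3(S)$. In (b) we may take the constant to be zero. Then only the particles outside $S$ contribute, and their total contribution is $O(\Lambda n^{-c})$.
\end{proof}

\subsection{The quadratic term}
We write $|\cdot|_\alpha$ for the H\"older seminorm.

\begin{lemma}\label{le:quad}
Let $\tau$ be admissible, $X$ rigid and $\nu=X-b$. If $\psi\in C^{1,\alpha}(\R)$ is supported in an interval of length $O(\ell)$, where $1/n\le\ell\le1$, then
\[
|\nu(\psi')|+\Big|\iint Q_\psi\,d\nu\,d\nu\Big|\le C\Lambda^3\,\ell\,n^{1-\alpha}\,|\psi'|_\alpha .
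\]
\end{lemma}

\begin{proof}
Take $|\psi'|_\alpha=1$. Let $\psi_1$ be the convolution of $\psi$ with an even mollifier at scale $1/n$, and let $\psi_2=\psi-\psi_1$. Then
\begin{align*}
|\psi_1''|&\le Cn^{1-\alpha},&|\partial_x\partial_yQ_{\psi_1}|&\le C\min(n^{2-\alpha},|x-y|^{\alpha-2}),\\
|\psi_2'|&\le Cn^{-\alpha},&|Q_{\psi_2}|&\le Cn^{-\alpha}/(1+n|x-y|).
\end{align*}
Both kernels vanish unless $x$ or $y$ lies in an interval of length $O(\ell)$. For $\psi_1$, integrate by parts in each variable and use $\|\nu\|_*\le\Lambda$. For $\psi_2$, use that $|\nu|$ is supported in a fixed compact set and gives mass at most $C\Lambda$ to each interval of length $1/n$.
\end{proof}

\subsection{Averages of local functions}
Let $r=n^{o(1)}$ be an integer. A \emph{local function} is a function $\phi=\phi_n$ on $(0,\infty)^{2r}$ whose supremum norm and Lipschitz constant are $n^{o(1)}$. For a particle $x\in X$, let $\phi(X,x)$ be its value on the $r$ gaps to the left and the $r$ gaps to the right of $x$, measured in the microscopic coordinate.

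\begin{lemma}\label{le:lln}
For each local function there are numbers $\bar\phi_n$, depending only on $n$, $\beta$ and $\phi$, with the following property. If $\tau$ is admissible and $b=1/\eps$ on $[x_0-L\eps,x_0+2L\eps]\subset B$, with $\eps$ of order $1/n$, then in the microscopic coordinate
\[
\frac1L\sum_{x\in X\cap[0,L]}\phi(X,x)-\bar\phi_n\to0\qquad\text{in }\PP_\tau\text{-probability}.
\]
\end{lemma}

\begin{proof}
We work in the microscopic coordinate. Let $t_i$ be the $(j_0+i)$th particle from the left, where $j_0=\lfloor b((-\infty,0])\rfloor$. For rigid $X$ we have $|t_i-i|\le\Lambda$ for $0\le i\le L+1$. Map $[t_0,t_{L+1}]$ affinely onto $[0,L]$, and let $y_1,\dots,y_L$ be the images of $t_1,\dots,t_L$. For rigid $X$ the vector $y$ lies in the convex set
\[
\mathcal R=\{e^{-\Lambda}\le y_1<\dots<y_L\le L-e^{-\Lambda},\ \ |y_i-i|\le5\Lambda\text{ for all }i\}.
\]
Let $U_0(y)=\int_0^L\log|y-t|\,dt$, which is convex on $[0,L]$. Define a reference probability measure, depending only on $n$ and $\beta$, by
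\[
\pi(dy)\propto\mathbf 1_{\mathcal R}(y)\prod_{i<j}(y_j-y_i)^\beta\prod_ie^{-\beta U_0(y_i)}\,dy .
\]

Condition on the particles other than $t_1,\dots,t_L$, and suppose that they are part of some rigid configuration. On $\mathcal R$, the conditional density of $y$ is proportional to that of $\pi$ times $\exp(\beta\sum_iU^{\eta}(y_i))$. Here $\eta$ is the affine image of the conditioned particles, minus that of $b$, plus Lebesgue measure on $[0,L]$. This measure is neutral, has $\|\eta\|_*\le C\Lambda$, and has constant density on $(0,L)$. In $(U^\eta)'(y)$, the part of $\eta$ within distance $\min(y,L-y)$ of $y$ cancels by symmetry. Integrating the rest by parts gives
\[
|(U^\eta)'(y)|\le\frac{C\Lambda}{\min(y,L-y)},\qquad0<y<L.
\]
Thus the oscillation of $U^\eta(y_i)$ on $\mathcal R$ is at most $C\Lambda^2$ for every $i$, and at most $C\Lambda^2/\min(i,L-i)$ when $\min(i,L-i)\ge10\Lambda$. Summing over $i$, we obtain for every Borel set $E$
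\begin{equation}\label{eq:dom}
\PP_\tau(X\text{ rigid},\ y\in E)\le e^{C\Lambda^3}\pi(E).
\end{equation}

On $\mathcal R$ the gaps $g_i=y_{i+1}-y_i$ are at most $11\Lambda$. So the density of $\pi$ is $e^{-a|g|^2/2}$ times a log-concave function, with $a=\beta/(11\Lambda)^2$. By Pr\'ekopa's theorem the same is true of the density of $g$. For such a density, a $1$-Lipschitz function deviates from its mean by more than $t$ with probability at most $2e^{-at^2/2}$; see \cite{ledoux}. The function
\[
\frac1L\sum_{i=r+1}^{L-r}\phi(g_{i-r},\dots,g_{i+r-1})
\]
has Lipschitz constant $n^{o(1)}L^{-1/2}$. It therefore deviates from its $\pi$-mean $\bar\phi_n$ by more than $L^{-1/4}$ with $\pi$-probability at most $2\exp(-L^{1/2}n^{-o(1)})$. This beats the factor in \eqref{eq:dom}. For rigid $X$, the affine map and the end terms change the average by at most $n^{o(1)}/L$.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

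We now carry out the plan described after Proposition \ref{pr:main}.

A sequence of smooth densities $\tau_n$ is called \emph{tame} if $\|\tau_n\|_1=O(1)$, $\|\tau_n\|_{C^2}=n^{o(1)}$, and $\tau_n$ is supported in $S\cap\{d\ge\delta_n\}$ with $\delta_n=n^{-o(1)}$. Every $\tau\in\cA$ has a tame approximation with the same mass on each component of $B$ and with $\|\tau-\tau_n\|_{3/2}=o(1/\Lambda)$. To construct it, cut off and mollify at scale $e^{-\sqrt{\log n}}$, and restore the masses with small multiples of fixed bump functions. If $\tau$ has integer mass, Corollary \ref{co:comp}(a) gives
\begin{equation}\label{eq:approx}
\Phi_n(\tau)-\Phi_n(\tau_n)\to0 .
\end{equation}

\subsection{Moving mass within a component}

\begin{lemma}\label{le:move}
Let $n^{-4/5}\le\ell\le1$, and let $\tau_0,\tau_1$ be smooth and admissible with $\tau_1-\tau_0=J'$. Suppose that $J$ is supported in an interval of length $O(\ell)$ and in $S\cap\{d\ge n^{-o(1)}\}$, and that
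\[
|J^{(k)}|+\ell\,|\tau_0^{(k)}|+\ell\,|\tau_1^{(k)}|\le n^{o(1)}\ell^{-k},\qquad k=0,1,2 .
\]
Then $\Phi_n(\tau_1)-\Phi_n(\tau_0)=O(n^{-\alpha/6})$.
\end{lemma}

\begin{proof}
Let $\tau_t=\tau_0+tJ'$ and $b=n\rho+\tau_t$. By \eqref{eq:shift},
\[
\frac d{dt}\Phi_n(\tau_t)=-\beta\,\E_{\tau_t}(X-b)(U^{J'})+\beta\gamma\int J'\log\rho .
\]
On the support of $J$, (A2) gives $b=n\rho\,(1+O(n^{-1/5+o(1)}))\ge n^{1-o(1)}$. Hence $\int J'\log b=\int J'\log\rho+O(n^{-1/5+o(1)})$. By (A3), $\psi=J/b$ satisfies $|\psi'|_\alpha\le n^{-1+o(1)}\ell^{-1-\alpha}$. By Lemma \ref{le:quad}, the bracket in \eqref{eq:stein} is at most $n^{o(1)}(n\ell)^{-\alpha}$ on rigid configurations. On the others, which have probability at most $n^{-10}$, it is at most $n^3$. So the derivative is $O(n^{-\alpha/6})$.
\end{proof}

Taking $\ell=1$ and using \eqref{eq:approx}, we see that for $\tau,\tau'\in\cA$ of integer mass
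\begin{equation}\label{eq:same}
\Phi_n(\tau)-\Phi_n(\tau')\to0\quad\text{if $\tau,\tau'$ agree in mass on each component of $B$.}
\end{equation}

\subsection{Adding a unit mass}

\begin{lemma}\label{le:unit}
Let $\tau=\tau_n$ be tame with integer mass, let $x_0\in B$, and fix $\ell>0$ with $[x_0,x_0+3\ell]\subset B$ and $\ell\le1$. Then $\Phi_n(\tau)-\Phi_n(\tau-\varphi_\ell)\to0$.
\end{lemma}

\begin{proof}
\emph{Reduction to a flat window.} Choose $\eps$ so that $b$ gives mass $5L$ to $[x_0-L\eps,x_0+4L\eps]$. Then $1/\eps\sim n\rho(x_0)$. Pass from $\varphi_\ell$ to $\varphi_{L\eps}$ in $O(\log n)$ steps, each reducing the scale by a factor at most $2$. By Lemma \ref{le:move}, this changes $\Phi_n(\tau-\varphi_\ell)$ by $o(1)$.

Next replace $b$ by the constant $1/\eps$ on the window. This adds to $\tau$ a neutral density of size $n^{1/4+o(1)}$ on an interval of length $O(n^{-3/4})$. Its $L^{3/2}$ norm is $n^{-1/4+o(1)}$, so Corollary \ref{co:comp}(a) applies both to $\tau$ and to $\tau-\varphi_{L\eps}$. We are now in the setting of Section \ref{sec:ins}. With the modified $\tau$, the difference in the statement equals $\log(\Gamma_n/\lambda_\beta)+o(1)$, where
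\[
\Gamma_n=\eps^{\beta/2-1}\frac{\cZ(\tau)}{\cZ(\tau-\varphi_{L\eps})}.
\]
We have to show that $\Gamma_n\to\lambda_\beta$.

\emph{Universality of $\Gamma_n$.} Fix Lipschitz functions $\chi_1,\chi_2$ with values in $[0,1]$. We take $\chi_1=0$ on $[0,\frac18]$ and $\chi_1=1$ on $[\frac14,\infty)$. We take $\chi_2$ compactly supported and equal to $1$ on $[-K,K]$, where $K=K(\beta)$ is chosen below. Put
\[
\chi(Y,s)=\chi_1(\dist(s,Y))\,\chi_2(W(Y,s)).
\]
Let $\chi^*(X,x)=\chi(Y,s)$ if $(X,x)$ is the image of $(Y,s)$ under insertion, and $\chi^*(X,x)=0$ if it is not an image. Define
\[
\mathsf A(Y)=\frac1L\int_0^L\chi(Y,s)e^{W(Y,s)}ds,\qquad \mathsf B(X)=\frac1L\sum_{x\in X}\chi^*(X,x).
\]
Both are bounded by a constant; for $\mathsf B$, note that the contributing particles are $\frac12$-separated. Multiply \eqref{eq:ins} by $\chi/L$ and integrate over $\|Y-b^-\|_*\le\Lambda$. This restriction holds if either $X$ or $Y$ is rigid, so
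\begin{equation}\label{eq:ratio}
\Gamma_n\big(\E_\tau\mathsf B+o(1)\big)=c_\beta\big(\E_{\tau-\varphi_{L\eps}}\mathsf A+o(1)\big).
\end{equation}

On rigid configurations, $\mathsf A$ and $\mathsf B$ are averages of local functions with $r=\lceil3R\rceil$, up to $O(\Lambda/L)$. For $\mathsf B$ use $\chi^*$, computed by deleting $x$ and shifting the particles on its right by $-1$. For $\mathsf A$ use the integral of $\chi e^W$ over the gap to the right of a particle, cut off at length $R$. In both cases compute $W$ from the $2r+1$ particles concerned. These functions are Lipschitz with constant $n^{o(1)}$: where $\dist(s,Y)\ge\frac18$, formula \eqref{eq:W} shows that $W$ is $Cr$-Lipschitz in the position of each particle. They do not depend on $V$, $\tau$ or $x_0$. By Lemma \ref{le:lln} there are bounded sequences $\mathsf a_n,\mathsf b_n$, depending only on $\beta$, such that
\begin{equation}\label{eq:univ}
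\Gamma_n(\mathsf b_n+o(1))=c_\beta(\mathsf a_n+o(1))
\end{equation}
for every choice of $V$, $\tau$ and $x_0$.

\emph{Calibration.} It now suffices to show that $\liminf\mathsf a_n>0$, and that $\Gamma_n\to\lambda_\beta$ in one example. Indeed, \eqref{eq:univ} then gives $\mathsf b_n=c_\beta\mathsf a_n/\lambda_\beta+o(1)$, and hence $\Gamma_n\to\lambda_\beta$ in general. Take $V=x^2/4$, $\tau=0$ and $x_0=0$. Here $B=(-2,2)$, $\rho=\sqrt{4-x^2}/2\pi$ and $c_V=\frac12$.

For this ensemble, Najnudel and Vir\'ag \cite{nv} proved that
\[
\E_0\big(X(E)-n\mu(E)\big)^2\le C_\beta\log(2+n|E|)
\]
for every interval $E$. So $\E_0D^\pm(t)^2\le C\log(2+t)$ for $t\le R$ and $s\in[0,L]$. By \eqref{eq:W} and the Cauchy--Schwarz inequality, $\E_0\big[|W|\,\mathbf 1_{\dist(s,X)\ge1/4}\big]\le C$. Choose $K$ so that the event $\{\dist(s,X)\ge\frac14,\ |W|>K\}$ has probability at most $\frac14$. For rigid $X$, the proportion of $s\in[0,L]$ with $\dist(s,X)\ge\frac14$ is at least $\frac12-o(1)$. Thus $\E_0\mathsf A\ge e^{-K}/5$. Flattening the window changes the law by $o(1)$ in total variation, so Lemma \ref{le:lln} gives $\liminf\mathsf a_n>0$.

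Let $\omega\in\cA$ be the arcsine density on $[-2,2]$. Since $B$ is connected, \eqref{eq:same} and the first step reduce $\Gamma_n\to\lambda_\beta$ to $\Phi_n(-\omega)\to0$. We have $U^\omega=0$ on $S$, so $I(n\rho-\omega)=I(n\rho)$, and $U^\omega$ may be dropped from the potential by Corollary \ref{co:comp}(b). Therefore $\cZ(0)/\cZ(-\omega)\sim e^{\beta n/2}M_n/M_{n-1}$, where by Mehta's integral
\begin{align*}
M_N&=\frac1{N!}\int_{\R^N}\prod_{j<k}|x_j-x_k|^\beta e^{-\beta n\sum x_j^2/4}dx\\
&=\frac{(2\pi)^{N/2}}{N!}\Big(\frac2{\beta n}\Big)^{\frac N2+\frac{\beta N(N-1)}4}\prod_{j=1}^N\frac{\Gamma(1+j\beta/2)}{\Gamma(1+\beta/2)}.
\end{align*}
Stirling's formula gives
\[
\frac{\cZ(0)}{\cZ(-\omega)}\sim\frac{2\pi(\beta/2)^{\beta/2}}{\Gamma(1+\beta/2)}\,n^{\beta/2-1}=\lambda_\beta\Big(\frac n{2\pi}\Big)^{\beta/2-1}.
\]
Since $\omega(\log\rho)=-\log2\pi$, this is the statement $\Phi_n(-\omega)\to0$.
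\end{proof}

Apply the lemma finitely many times, together with \eqref{eq:approx} and \eqref{eq:same}. We find that for $\tau,\sigma\in\cA$, with $\tau$ of integer mass,
\begin{equation}\label{eq:per}
\Phi_n(\tau+\sigma)-\Phi_n(\tau)\to0
\end{equation}
whenever $\sigma$ has integer mass on each component of $B$.

\subsection{Crossing a zero of the density}

\begin{lemma}\label{le:cross}
The limit \eqref{eq:per} holds whenever $\vec\sigma\in\Z^q$.
\end{lemma}

\begin{proof}
By what we have proved, it suffices to treat $\sigma$ with masses $t$ and $-t$, $0<t<1$,on two components of $B$ which meet at a point $z$, and with mass zero on the others. Centre $\varphi_\ell$ at $z$, let $\check\varphi_\ell$ be its reflection in $z$, and for a small fixed $\ell$ put
\[
\sigma_T=\frac1T\int_0^T\big(\varphi_{\ell e^{-r}}-\check\varphi_{\ell e^{-r}}\big)\,dr\in\cA .
\]
The mutual energy of the dipoles with parameters $r$ and $r'$ is $O(e^{-|r-r'|})$, so $I(\sigma_T)=O(1/T)$. Reversing its sign if necessary, $t\sigma_T$ has the same masses as $\sigma$.

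Let $\phi_n(u)=\Phi_n(\tau+u\sigma_T)$. We know that $\phi_n(u+1)-\phi_n(u)\to0$ for each $u$. By \eqref{eq:shift}, $\phi_n(u)+\frac\beta2u^2I(\sigma_T)$ is a log-Laplace transform plus an affine function, so it is convex. Using this on $[0,1]$ and on $[t-1,t]$ gives
\[
\phi_n(t)\le\phi_n(0)+\tfrac\beta8I(\sigma_T)+o(1),\qquad \phi_n(0)\le\phi_n(t)+\tfrac\beta8I(\sigma_T)+o(1).
\]
By \eqref{eq:same}, $\phi_n(t)=\Phi_n(\tau+\sigma)+o(1)$. Now let $T\to\infty$.
\end{proof}

\subsection{The filling fractions and the conclusion}

\begin{proof}[Proof of Proposition \ref{pr:main}]
By Lemma \ref{le:cross} and the periodicity of $\Theta$, we may assume that $\tau=e_t$ with $\sum t_i=0$. For $q=1$ there is nothing left to prove.

Partition $\R$ into $q$ intervals, the $i$th containing $S_i$ in its interior. Let $\xi_{n,i}$ be the number of particles in the $i$th interval minus $n\mu(S_i)$. Let $w$ be the step function on this partition which agrees with $U^{e_t}$ on $S$. Then $\nu_n(w)=-I(e_t,e_{\xi_n})$. By \eqref{eq:shift} and Corollary \ref{co:comp}(b),
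\begin{equation}\label{eq:fill}
e^{\Phi_n(e_t)}\sim e^{\beta\gamma e_t(\log\rho)-\frac\beta2I(e_t)}\,\E_0\,e^{\beta I(e_t,e_{\xi_n})}=\E_0\,\frac{G(\xi_n-t)}{G(\xi_n)} .
\end{equation}
For $t\in\Z^q$ the left side tends to $1$ by Lemma \ref{le:cross}. Hence the Laplace transform of $\xi_n$ is bounded at all points of a lattice spanning the hyperplane $\sum t_i=0$, and by convexity at every point of this hyperplane.

Consider any subsequence along which $n\vec\mu\to\theta$ modulo $\Z^q$ and $\xi_n$ converges in law to some $\xi$. Put $a(m)=\PP(\xi=m)/G(m)$, for $m\in\Z^q-\theta$ with sum zero. Then \eqref{eq:fill} converges to $\sum_ma(m)G(m-t)$. By Lemma \ref{le:cross}, this function of $t$ is unchanged by integer shifts $j$ with sum zero, that is,
\[
\sum_ma(m+j)G(m-t)=\sum_ma(m)G(m-t)\qquad\text{for all }t.
\]
Uniqueness of Laplace transforms gives $a(m+j)=a(m)$. So $a=1/\Theta(\theta)$, and the limit of \eqref{eq:fill} is $\Theta(\theta+t)/\Theta(\theta)$. Since every subsequence has a further subsequence of this kind, the proposition follows.
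\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
The function $f-U^{\sigma_f}$ is constant on $S$ and H\"older continuous near $S$. By Corollary \ref{co:comp}(b) and \eqref{eq:shift},
\[
\E\,e^{\nu_n(f)}\sim\E\,e^{\nu_n(U^{\sigma_f})}=e^{I(\sigma_f)/2\beta}\,\frac{\cZ(-\sigma_f/\beta)}{\cZ(0)}=e^{\mathsf m(f)+\mathsf v(f)/2+\Phi_n(-\sigma_f/\beta)} .
\]
Proposition \ref{pr:main} now gives \eqref{eq:main}. The last statement follows by applying it to all real multiples of $f$.
\end{proof}

\section{Singular points outside the support}\label{sec:out}

For analytic $V$, the only case not covered so far is that in which $\zeta$ vanishes somewhere outside $S$. For $\beta=2$ this is the birth of a cut, see \cite{claeys}. For general $\beta$ and a quadratic zero, Fan, Guionnet, Song and Wang \cite{fgsw} found that particles escape from the support when $\beta<1$ but not when $\beta>1$. Proposition \ref{pr:main} allows the number of particles to vary, and this lets us determine the effect of such points on linear statistics.

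By Remark \ref{rem:analytic}, the set $O=\{a\notin S:\zeta(a)=0\}$ is finite, and $\zeta(x)\sim c_a(x-a)^{p_a}$ near $a\in O$, with $c_a>0$ and $p_a$ even.

\begin{definition}
For $a\in O$ let
\[
E_a(j)=j\Big(1-\frac\beta2\Big)-\frac{j+\beta j(j-1)/2}{p_a},\qquad j=0,1,2,\dots,
\]
and let $\mathcal K$ be the set of $k=(k_a)_{a\in O}$ such that each $k_a$ maximizes $E_a$. For any vector $k$ of nonnegative integers, put $|k|=\sum k_a$ and $\delta_k=\sum k_a\delta_a$. Let $\omega_k\in\cA$ be the density of mass $|k|$ for which $U^{\omega_k}-U^{\delta_k}$ is constant on $S$. Finally, let
\begin{multline*}
w_k=\lambda_\beta^{-|k|}\,e^{\beta\gamma\omega_k(\log\rho)-\frac\beta2I(\omega_k)+\beta I(\omega_k,\delta_k)}\prod_{a<a'}|a-a'|^{\beta k_ak_{a'}}\\
\times\prod_{a\in O}\frac1{k_a!}\int_{\R^{k_a}}\prod_{i<j}|y_i-y_j|^\beta e^{-\beta c_a\sum y_i^{p_a}}dy .
\end{multline*}
\end{definition}

\begin{theorem}\label{th:out}
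Let $\beta>0$, and let $V$ be any real analytic potential with $\liminf_{|x|\to\infty}V(x)/\log|x|>1$. Let $f$ be a bounded real Borel function which is $C^{1,\alpha}$ near $S$ and continuous near $O$. Then
\[
\E\,e^{\nu_n(f)}\sim e^{\mathsf m(f)+\mathsf v(f)/2}\,\frac{\sum_{k\in\mathcal K}w_k\,e^{\delta_k(f)-\omega_k(f)}\,\Theta(n\vec\mu-\vec\omega_k-\vec\sigma_f/\beta)}{\sum_{k\in\mathcal K}w_k\,\Theta(n\vec\mu-\vec\omega_k)} .
\]
\end{theorem}

\begin{proof}
Raise $V$ slightly near the points of $O$. This leaves $\mu$ unchanged and gives a potential satisfying Assumption \ref{ass}, to which $\cZ(\tau)$ will refer. Let $\mathcal I(f)=\frac1{n!}\int e^{-\beta H_0+\nu_n(f)}$, with $H_0$ computed from the original $V$. Then $\E e^{\nu_n(f)}=\mathcal I(f)/\mathcal I(0)$.

Proposition \ref{pr:rig} uses only (A1), so it applies to the original ensemble tilted by $e^{\nu_n(f)}$. Fix a sufficiently small $c\in(0,1/\max p_a)$. With probability $1-o(1)$, every particle is within $n^{-c}$ of $S\cup O$. Suppose that $j$ of them are this close to $a\in O$. Subtracting their potential from $h$ leaves a function which is harmonic in a fixed disc around $a$, and at most $C\log n+Cj$ on its boundary. Evaluating at $a+i/n$ gives
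\[
-C\log n\le C\log n+Cj+j\log(2n^{-c}),
\]
so $j$ is bounded by a constant. Up to a factor $1+o(1)$, then, $\mathcal I(f)$ is a sum over finitely many $k$ of the contributions of configurations $X=X'+Y$, where $X'$ is within $n^{-c}$ of $S$ and $Y$ has $k_a$ points within $n^{-c}$ of each $a$.

Fix $k$, and put $\tau=-\omega_k-\sigma_f/\beta$ and $\nu'=X'-n\rho-\tau$. Expanding $\cE$,
\begin{multline*}
-\beta H_0(X)+\nu_n(f)=-\beta H_\tau(X')+\nu'\big(\beta U^\tau+\beta U^Y+f\big)\\
-\frac\beta2I(\tau)-\beta I(\tau,Y)+(\tau+Y)(f)+\beta\sum_{i<j}\log|y_i-y_j|-\beta n\sum_i\zeta(y_i).
\end{multline*}
The function $\beta U^\tau+\beta U^{\delta_k}+f$ is constant on $S$, and $U^Y-U^{\delta_k}$ is $O(n^{-c})$ in $C^1$ near $S$. So the second term on the right is $o(1)$ for rigid $X'$, uniformly in $Y$. As in Corollary \ref{co:comp}, the integral over $X'$, divided by $(n-|k|)!$, gives $(1+o(1))\cZ(\tau)$. This is evaluated by Proposition \ref{pr:main}. The integral over $Y$ is evaluated by rescaling $y-a$ by $n^{-1/p_a}$. Since $I(\sigma_f,\delta_k-\omega_k)=0$ and $\sigma_f(f)=-I(\sigma_f)$, the contribution of $k$ is asymptotic to
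\[
\frac{\cZ(0)}{\Theta(n\vec\mu)}\,e^{\mathsf m(f)+\mathsf v(f)/2}\;n^{\sum_aE_a(k_a)}\,w_k\,e^{\delta_k(f)-\omega_k(f)}\,\Theta(n\vec\mu+\vec\tau).
\]
As $\Theta$ lies between two positive constants, only $k\in\mathcal K$ contribute at leading order. Dividing by the same expression for $f=0$ finishes the proof.
\end{proof}

\begin{remark}
The maximizer of $E_a$ is $\max(0,\lceil\gamma p_a-1/\beta\rceil)$, unless $\gamma p_a-1/\beta$ is a nonnegative integer. In that case this integer and the next one both maximize. Thus for $\beta\ge2$ the points of $O$ have no effect. For $\beta=1$, one cut and a single exterior point with $p_a=2$, the limit law is a mixture of two Gaussians with the same variance.
\end{remark}

Some questions remain. Our proof gives no rate of convergence. The step in Lemma \ref{le:cross} is soft, and a quantitative version would be the first thing needed to let the number of linear statistics grow with $n$, as in \cite{webb}. We also do not know how far the regularity $C^{2,\alpha}$ can be lowered, or whether the answer depends on $\beta$. Finally, Lemma \ref{le:cross} rests on the fact that a point has zero logarithmic capacity. It would be interesting to know what happens for smooth potentials whose equilibrium density vanishes on a Cantor set of positive capacity.

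\end{document}
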